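\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Or{\mathcal O}
\newcommand\E{\mathcal E}
\newcommand\K{\mathcal K}
\newcommand\id{\mathrm{id}}
\numberwithin{equation}{section}

\title{Deformations of 2-orbifolds all of whose geodesics are closed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract:} We extend Guillemin's theorem on Zoll deformations of the round sphere to every Riemannian $2$-orbifold all of whose geodesics are closed. In particular, each bad $2$-orbifold carries families, of arbitrarily large dimension, of such metrics without any symmetry. A localized form of the theorem shows that every smooth Riemannian surface is locally isometric to a Zoll sphere.

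\section{Introduction and statement of the main result}

A Riemannian metric on a connected $2$-orbifold $\Or$ is called a {\it Besse metric} if all its geodesics are closed. On the sphere the geodesics are then simple and of equal length [GG81], and one speaks of a {\it Zoll metric}. By a theorem of Lange [La20], $\Or$ carries a Besse metric exactly when it is compact with positive Euler characteristic. Thus $\Or$ is either {\it spherical}, i.e. a finite quotient of $S^2$, or {\it bad}, i.e. not covered by a manifold. The bad orbifolds are the spindles $S^2(m,n)$, with cone points of orders $m\neq n$, and their quotients by a reflection.

The classical examples on $S^2(m,n)$ are the metrics of revolution
\begin{equation}\label{rev}
\Big(\frac{m+n}{2}+h(\cos r)\Big)^2dr^2+\sin^2r\,d\vartheta^2,
\end{equation}
where $h$ is smooth and odd, $|h|<(m+n)/2$ and $h(1)=(m-n)/2$ (see [Be78], [La20]).

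If $e^{2u_t}g$ is a family of Besse metrics with a fixed period and $u_t=tf+O(t^2)$, the first variation of length shows that $f$ belongs to
$$
\K(\Or):=\Big\{f\in C^\infty(\Or):\ \int_c f\,ds=0\ \text{ for every closed geodesic } c\Big\}.
$$
Guillemin [Gu76] proved the converse for the round sphere, where $\K$ consists of the odd functions. LeBrun and Mason [LeM02], [LeM10] studied Zoll spheres by means of analytic discs attached to totally real surfaces. Ambrozio and Guajardo [AG] proved an equivariant form of Guillemin's theorem, which applies to the round spherical orbifolds. Related deformation problems are treated in [ABB24], [AMN25], [BP26], [La26].

A bad orbifold has no metric of constant curvature and no manifold cover, so these theorems on the sphere do not apply to it. The need for an orbifold deformation theory was pointed out by Lange and Mettler [LM22, \S1.2]. To our knowledge, all the Besse metrics constructed so far on bad spindles are rotationally symmetric (see [GUW09], [La20]), and it was open whether others exist.

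We prove the following.

\vskip 0.2cm
\noindent{\bf Main theorem.} {\it Let $g$ be any Besse metric on a $2$-orbifold $\Or$, orientable or not.
\begin{enumerate}[\rm(i)]
\item For each $f\in\K(\Or)$ there is a smooth family $u_t=tf+O(t^2)$ in $C^\infty(\Or)$ such that $e^{2u_t}g$ is a Besse metric for small $t$, with geodesic flow conjugate to that of $g$.
\item If $\Or$ is not covered by $\R P^2$, then $g$ is a $C^\infty$-limit of Besse metrics with trivial isometry group. Each of these lies in families, of arbitrarily large dimension, of pairwise non-isometric Besse metrics with trivial isometry group.
\end{enumerate}}
\vskip 0.2cm

The exception in (ii) is necessary, since Besse metrics on $\R P^2$ have constant curvature [Pr09].

A Finsler metric of constant curvature $1$ on $S^2$ has a Killing field or has only closed geodesics [BFIMZ21]. The examples of [LM22], whose geodesics are all closed but of unequal lengths, have both properties. The main theorem shows that unequal lengths do not force a Killing field.

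\begin{cor}\label{fin}
For every rational $\ell\in(1/2,1)$ there are Finsler metrics of constant curvature $1$ on $S^2$ with no non-zero Killing field, all of whose geodesics are closed, the shortest having length $2\pi\ell$.
\end{cor}

Our construction also allows the metric to be prescribed on part of the orbifold (Theorem \ref{gen}). It follows that the Zoll property imposes no local restriction on a metric.

\begin{cor}\label{germ}
Every point of a smooth Riemannian surface has a neighborhood isometric to an open subset of a Zoll sphere.
\end{cor}

We follow Guillemin in combining the Nash--Moser theorem with the ellipticity of the normal operator of the geodesic Radon transform. On the round sphere this operator is inverted by spherical harmonics. In Section 3 we prove its injectivity for every Besse metric, by extending first integrals to analytic discs attached to the unit tangent bundle. In Section 4 we invert its weighted perturbations with tame estimates. We work on slices transverse to the flow, so that cone points and exceptional geodesics need no separate treatment. The results are proved in Section 5, where symmetries are removed by a study of conjugate points.

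\section{Definitions and preliminaries}

If $\Or$ is orientable we put $M=\Or$ and $\iota=\id$. Otherwise $M$ is the orientation double cover and $\iota$ is its deck involution. Functions on $\Or$ are identified with $\iota$-invariant functions on $M$, and we write $\K=\K(M)$.

We use the following facts from [La20]. The orbifold $M$ is compact and has positive Euler characteristic. Its unit tangent bundle $\pi:N\to M$ is a closed connected $3$-manifold. The geodesic flow $\varphi_t$ on $N$ satisfies $\varphi_T=\id$ for some $T>0$. If $M=S^2(m,n)$, then $N$ is a lens space with fundamental group $\Z/(m+n)$.

Let $R_\theta(v)=e^{i\theta}v$ and $\sigma=R_\pi$. Denote by $X$ and $V$ the generators of $\varphi_t$ and $R_\theta$, and put $H=[V,X]$. Then $X,H,V$ is a frame, and
\begin{equation}\label{frame}
dR_\theta(X)=\cos\theta\,X-\sin\theta\,H,\qquad d\varphi_t(V)=J(t)H+J'(t)V,
\end{equation}
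where $J''+KJ=0$ along the geodesic, $J(0)=0$ and $J'(0)=1$. The field $X$ is the Reeb field of the Liouville form $\alpha$. We have $\sigma^*\alpha=-\alpha$ and $\sigma_*X=-X$. A function or a form on $N$ is called {\it even} or {\it odd} according to its behaviour under $\sigma^*$.

We identify $C^\infty(M)$ with the $R_\theta$-invariant smooth functions on $N$. The two averages
$$
\Pi w=\frac1T\int_0^Tw\circ\varphi_t\,dt,\qquad Pw=\frac1{2\pi}\int_0^{2\pi}w\circ R_\theta\,d\theta
$$
are orthogonal projections in $L^2(N)$, and $\K=\{f\in C^\infty(M):\Pi f=0\}$. Let $\E$ be the space of real, smooth, even, $\varphi_t$-invariant functions, and let $\E^s$ be its closure in $H^s(N)$. The dual of $\E^s$ is $\E^{-s}$. We write $\|\cdot\|_s$ for Sobolev norms and $|\cdot|_k$ for $C^k$ norms.

Since $J(T)=0$, the function $J$ has a first positive zero $t(v)$. This zero is simple, so it depends smoothly on $v\in N$. We put $\tau(v)=\varphi_{t(v)}(v)$.

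\begin{defn}
A function $\chi\in C^\infty(M)$, $\chi\ge0$, is an elliptic weight if for each $v\in N$ there is $j\geq0$ with $\chi(\tau^jv)>0$. It is admissible if, in addition, the only $w\in\E$ with $\chi Pw=0$ is $w=0$.
\end{defn}

For $u\in C^\infty(M)$, the map $v\mapsto e^{-u}v$ pulls the Liouville form of $e^{2u}g$ back to $e^u\alpha$. Hence, if a diffeomorphism $\Phi$ of $N$ satisfies
\begin{equation}\label{main}
\Phi^*\alpha=e^u\alpha,
\end{equation}
then the geodesic flows of $e^{2u}g$ and $g$ are conjugate, and $e^{2u}g$ is Besse. We look for $\Phi$ in the form $\Phi_Y(p)=\exp_pY(p)$. Here $\exp$ is the exponential map of the Sasaki metric and $Y$ is a small $\sigma$-invariant vector field, so that $\Phi_Y$ commutes with $\sigma$.

\begin{lem}\label{coh}
Let $\xi$ be an odd $1$-form on $N$ with $\Pi(\xi(X))=0$. There is a $\sigma$-invariant vector field $Z_\xi$ with $L_{Z_\xi}\alpha=\xi$. The map $\xi\mapsto Z_\xi$ is linear and tame, and it commutes with the isometries of $M$.
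\end{lem}

\begin{proof}
Put $h=T^{-1}\int_0^Tt\;\xi(X)\circ\varphi_t\,dt$. An integration by parts gives $Xh=\xi(X)$. Since $\xi(X)$ is even and has zero averages, the substitution $t\mapsto T-t$ shows that $h$ is odd. The form $\xi-dh$ annihilates $X$, so there is a unique $Z$ with $\alpha(Z)=h$ and $i_Zd\alpha=\xi-dh$. Cartan's formula gives $L_Z\alpha=\xi$. The other assertions follow from these formulas and from uniqueness.
\end{proof}

We refer to [Ha82] for tame spaces and maps. Spaces of smooth sections over $N$ are tame, and so are their subspaces of invariants under a compact group. Products, compositions and inversion of diffeomorphisms are smooth tame operations. We need two further results.

\vskip 0.2cm
\noindent{\bf Theorem} ([Ha82], II.3.1.1 and III.1.1.3). {\it
{\rm (H1)} If a smooth tame family of linear maps has a continuous tame family of inverses, then the family of inverses is smooth tame.

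{\rm (H2)} Let $\Lambda$ be a smooth tame map from an open subset $U$ of a tame space to a tame space. If $D\Lambda$ has a smooth tame family of right inverses on $U$, then $\Lambda$ has a smooth tame right inverse on a neighborhood of each point of $\Lambda(U)$.}

\section{Analytic discs attached to the unit tangent bundle}

Each $v\in N$ defines an analytic disc $\zeta\mapsto\zeta v$, $|\zeta|\le1$, in the tangent bundle. Its centre lies on $M$ and its boundary lies on $N$. If $w$ is a real function on $N$, we add to it $i$ times its harmonic conjugate on each of these circles. The sum extends holomorphically to the discs:
\begin{equation}\label{disc}
F(\zeta v)=Pw(v)+2\sum_{n\ge1}w_n(v)\zeta^n,\qquad
w_n(v)=\frac1{2\pi}\int_0^{2\pi}w(R_\theta v)e^{-in\theta}d\theta .
\end{equation}
We show that, for an even first integral $w$ with $Pw=0$, the leading coefficient of $F$ along $M$ is a holomorphic differential. This computation goes back to Guillemin and Kazhdan [GK80]; see [BLP24] for its interpretation on the disc bundle.

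\begin{lem}\label{inj}
If $w\in\E$ and $Pw=0$, then $w=0$. Thus the weight $\chi\equiv1$ is admissible.
\end{lem}

\begin{proof}
Suppose that $w\ne0$, and let $n$ be the least positive integer with $w_n\not\equiv0$. Since $w$ is even, $n\geq 2$. Also $w_{n-2}\equiv0$; for $n=2$ this is the hypothesis $Pw=0$.

In an orbifold chart take an isothermal coordinate, so that $g=e^{2\lambda}|dz|^2$, and let $\theta=\arg dz(v)$. Then
$$
X=e^{-\lambda}\left[e^{i\theta}(\partial_z+i\lambda_z\partial_\theta)+e^{-i\theta}(\partial_{\bar z}-i\lambda_{\bar z}\partial_\theta)\right].
$$
Write $w_j=c_j(z)e^{ij\theta}$. The coefficient of $e^{i(n-1)\theta}$ in the equation $Xw=0$ is
$$
(\partial_z-(n-2)\lambda_z)c_{n-2}+(\partial_{\bar z}+n\lambda_{\bar z})c_n=0 .
$$
Hence $e^{n\lambda}c_n$ is holomorphic. As $w_n(v)=e^{n\lambda}c_n\,dz(v)^n$, the local expressions $e^{n\lambda}c_n\,dz^n$ define a non-zero holomorphic $n$-differential on the orbifold $M$.

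The sum of the orders of its zeros, each divided by the order of the local group, is $-n$ times the Euler characteristic of $M$. This number is negative, a contradiction.
\end{proof}

\section{Transversality of the two circle actions and the normal operator}

For a small $Y$ and an even function $b$, put $\Phi=\Phi_Y$ and define $A=A_{Y,b}:\E\to\E$ by
$$
Aw=\Pi\big(b\cdot P(w\circ\Phi)\circ\Phi^{-1}\big).
$$
Let $r_\theta=\Phi R_\theta\Phi^{-1}$. Since $r_\pi=\sigma$ and $w$ is even,
\begin{equation}\label{A}
Aw(p)=\frac1{\pi T}\int_{\R/T\Z}\int_{\R/\pi\Z}b(\varphi_tp)\,w(r_\theta\varphi_tp)\,d\theta\,dt .
\end{equation}

\subsection{Local form of the operator}
A {\it slice} is an embedded disc $\{y\in\R^2:|y|\le4\}\subset N$ transverse to $X$. Invariant distributions can be restricted to slices.

For a smooth function $a(y,\rho,\omega)$ on $\R^2\times\R\times S^1$, supported in $\{|y|\le3,\ |\rho|\le1/2\}$, put
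$$
T_aw(y)=\int_{S^1}\int_\R a(y,\rho,\omega)\,w(y+\rho\omega)\,d\rho\,d\omega .
$$
The kernel of $T_a$ at $(y,y+z)$ is
$$|z|^{-1}\big[a(y,|z|,z/|z|)+a(y,-|z|,-z/|z|)\big].$$
So $T_a$ is a pseudodifferential operator of order $-1$, with principal symbol
\begin{equation}\label{symb}
\frac{2\pi}{|\xi|}\sum_{\omega\perp\xi}a(y,0,\omega),
\end{equation}
and each seminorm of its full symbol is bounded by a $C^k$ norm of $a$ (see [H\"o], \S\S18.1--18.2). Consequently there is an integer $m_0$ such that, for each fixed $\beta\in C_c^\infty(\R^2)$,
\begin{equation}\label{Ta}
\|T_aw\|_1\le C|a|_{m_0}\|w\|_0,\qquad \|[T_a,\beta]w\|_1\le C|a|_{m_0}\|w\|_{-1}.
\end{equation}
Note also that $\partial_yT_aw=T_a\partial_yw+T_{\partial_ya}w$.

\begin{lem}\label{loc}
Fix a slice. If $Y$ is small in $C^3$ and $b$ stays bounded, then
$$Aw=T_aw+Sw\quad\text{on }\{|y|\le2\},$$
where $Sw(y)=\int_Ns(y,p)w(p)\,dp$. The functions $a$ and $s$ are smooth and satisfy
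\begin{equation}\label{amp}
|a|_k+|s|_k\le C_k(1+|Y|_{k+2}+|b|_k).
\end{equation}
They depend continuously in $C^k$ on $(Y,b)\in C^{k+3}$. If $Y=0$, the principal symbol of $T_a$ at $(y,\xi)$ is a combination, with positive coefficients, of the values of $b$ on one orbit of $\tau$. If the covector extending $\xi$ and annihilating $X$ also annihilates $V$, this is the orbit of $y$.
\end{lem}

\begin{proof}
Let $\eta(\theta)\geq0$ be a cut-off function supported in $|\theta|<\varepsilon$ and equal to $1$ near $0$. We split \eqref{A} using $\eta$ and $1-\eta$.

{\it Small angles.} Let $|y|\le3$ and $|\theta|\le\varepsilon$. The point $\varphi_{-t}r_\theta\varphi_ty$ is close to $y$, and equals $y$ when $\theta=0$. Its projection to the slice along $X$ can therefore be written $y+\theta e(y,t,\theta)$, with $e$ smooth and $T$-periodic in $t$. By invariance,
$$w(r_\theta\varphi_ty)=w\big(y+\theta e(y,t,\theta)\big).$$
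For $Y=0$ and $\theta=0$, the vectors $e$ and $\partial_te$ are the projections of $d\varphi_{-t}(V)$ and $-d\varphi_{-t}(H)$. They are independent because $X,H,V$ is a frame. Hence the map
$$
(t,\theta)\longmapsto(\rho,\omega)=\big(\theta|e|,\ e/|e|\big)
$$
is a local diffeomorphism with $|\rho|<1/2$, once $\varepsilon$ and then $Y$ are small. We define $a\,d\rho\,d\omega$ as the image of $(\pi T)^{-1}\eta(\theta)b(\varphi_ty)\,d\theta\,dt$ under this map, cut off outside $\{|y|\leq 2\}$.

{\it Other angles.} We replace $w$ by $\Pi w$, which introduces a third variable of integration $t'$. For $Y=0$, the partial derivatives of the map
$$
(t,\theta,t')\longmapsto\varphi_{t'}r_\theta\varphi_ty\in N
$$
are the images under $d\varphi_{t'}$ of $\cos\theta\,X-\sin\theta\,H$, of $V$ and of $X$, by \eqref{frame}. They are independent, as $\sin\theta\ne0$ on the support of $1-\eta$. So this map is a local diffeomorphism for small $Y$, and the image of the density is a smooth kernel $s$.

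{\it Estimates.} In both cases, choose a finite partition of unity, independent of $Y$, on whose supports the map is an embedding for all small $Y$. Each piece of $a$ or $s$ is then obtained from $Y$ and $b$ by products, compositions and inversions. At most two derivatives are lost: one in the division by $\theta$ and one in the Jacobian. The estimates for these operations in [Ha82, II.2] give \eqref{amp} and the continuity.

{\it The symbol.} Let $Y=0$. The map $t\mapsto e(y,t,0)/|e(y,t,0)|$ is a covering of $S^1$ by $\R/T\Z$. So \eqref{symb} is a positive combination of the values $b(\varphi_ty)$, over the non-empty set of times $t$ with $\xi\cdot e(y,t,0)=0$. By \eqref{frame}, $e(y,t_1,0)$ and $e(y,t_2,0)$ are parallel exactly when $t_1$ and $t_2$ are conjugate times. Hence these points $\varphi_ty$ form one orbit of $\tau$. Finally, $e(y,0,0)$ is the projection of $V$, which gives the last assertion.
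\end{proof}

\subsection{Inversion of the operator}
Fix finitely many slices such that every orbit of $\varphi_t$ meets one of their unit discs $\{|y|<1\}$. For an invariant $w$, the norm $\|w\|_s$ is equivalent to the sum of its $H^s$ norms on these unit discs. It is also equivalent to the sum of its $H^s$ norms on the full slices.

\begin{lem}\label{fred}
Let $\chi$ be an elliptic weight. The kernel of $A_{0,\chi}:\E^s\to\E^{s+1}$ is finite dimensional and equals $\{w\in\E:\chi Pw=0\}$. If $\chi$ is admissible, this operator is an isomorphism for every $s\in\R$.
\end{lem}

\begin{proof}
By Lemma \ref{loc}, $T_a$ is elliptic on $\{|y|\le2\}$ in each slice. Hence an invariant distribution $w$ is smooth if $A_{0,\chi}w$ is smooth, and
$$\|w\|_s\le C_s\big(\|A_{0,\chi}w\|_{s+1}+\|w\|_{s-1}\big).$$
So the range is closed, and the kernel is a finite dimensional subspace of $\E$. The identity $\langle A_{0,\chi}w,w\rangle=\int_N\chi(Pw)^2$ describes the kernel. The adjoint is the same operator, acting from $\E^{-s-1}$ to $\E^{-s}$. Thus injectivity implies surjectivity.
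\end{proof}

\begin{cor}\label{dec}
Every distribution $h$ on $M$ which annihilates $\K$ has the form $Pw$, with $w\in\E^s$ for some $s$.
\end{cor}

\begin{proof}
By Lemmas \ref{inj} and \ref{fred}, the operator $Q=PA_{0,1}^{-1}\Pi$ is defined on functions and distributions on $M$. It is symmetric, and $f-Qf\in\K$ for every $f\in C^\infty(M)$. Hence $h=Qh$.
\end{proof}

\begin{lem}\label{tame}
Let $\chi$ be admissible and let $r=m_0+4$. For $(Y,b)$ in a $C^r$-neighborhood of $(0,\chi)$, the operator $A_{Y,b}:\E\to\E$ is bijective, and the inverses form a smooth tame family.
\end{lem}

\begin{proof}
By \eqref{Ta} and Lemma \ref{loc}, $A=A_{Y,b}$ is close to $A_{0,\chi}$ in the norm of operators $\E^0\to\E^1$. So it is invertible between these spaces, and
\begin{equation}\label{low}
\|w\|_0\le C\|Aw\|_1 .
\end{equation}
The operators $T_a$ remain elliptic, so $A$ is also bijective on $\E$.

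In each slice take $\beta\in C_c^\infty(\{|y|<2\})$ equal to $1$ on the unit disc. For $(Y,b)=(0,\chi)$, ellipticity gives
\begin{equation}\label{ell}
\|\psi\|_0\le C\big(\|T_a\psi\|_1+\|\psi\|_{-1}\big)\qquad\text{if }\ \operatorname{supp}\psi\subset\operatorname{supp}\beta .
\end{equation}
By \eqref{Ta}, this holds uniformly for $(Y,b)$ in a $C^r$-neighborhood of $(0,\chi)$. For a multi-index $\mu$ of length $k\ge1$ we have
$$
T_a(\beta\partial^\mu w)=\beta\partial^\mu(Aw-Sw)+[T_a,\beta]\partial^\mu w-\sum_{0<\nu\le\mu}\binom\mu\nu\beta\,T_{\partial_y^\nu a}\partial^{\mu-\nu}w .
$$
Apply \eqref{ell} to $\psi=\beta\partial^\mu w$ and sum over $\mu$ and over the slices. Using \eqref{Ta}, we obtain
$$
\|w\|_k\le C_k\Big(\|Aw\|_{k+1}+|s|_{k+1}\|w\|_0+\|w\|_{k-1}+\sum_{j=1}^k|a|_{m_0+j}\|w\|_{k-j}\Big).
$$
By interpolation, each term of the last sum is at most
$$C_k\big(|a|_{m_0+1}\|w\|_{k-1}+|a|_{m_0+k}\|w\|_0\big),$$
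and $|a|_{m_0+1}$ is bounded on our neighborhood. We absorb $\|w\|_{k-1}$ by means of $\|w\|_{k-1}\le\delta\|w\|_k+C_{k,\delta}\|w\|_0$. Then \eqref{amp} and \eqref{low} give
$$
\|w\|_k\le C_k\Big(\|Aw\|_{k+1}+\big(1+|Y|_{k+r}+|b|_{k+r}\big)\|Aw\|_1\Big),
$$
on a neighborhood which does not depend on $k$.

Thus the family of inverses is tame. It is continuous, by this estimate and the identity $A^{-1}-A'^{-1}=A^{-1}(A'-A)A'^{-1}$. The family $A_{Y,b}$ is smooth tame by its definition, so (H1) applies.
\end{proof}

\section{Proof of the main Theorem}

\subsection{Construction of the deformations}
Part (i) follows from (a) below, applied with $G=\{\id,\iota\}$ and $E=\R f$, after a rescaling of $t$. In (b) the correction is localized by a weight in the normal operator, a device familiar from Corvino's work on scalar curvature [Co00].

\begin{thm}\label{gen}
{\rm(a)} Let $G$ be a compact group of isometries of $M$, and let $E\subset\K$ be a finite dimensional space of $G$-invariant functions. There is a smooth family of $G$-invariant functions $u_1(t,f)$, defined near $0\in\R\times E$, such that \eqref{main} has a $G$-equivariant solution $\Phi$ for
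$$u(t,f)=tf+t^2u_1(t,f).$$

{\rm(b)} Let $\chi$ be an admissible weight. For every $u_0$ near $0$ in $C^\infty(M)$ there is $\psi\in C^\infty(M)$ such that \eqref{main} has a solution for $u=u_0+\chi\psi$.
\end{thm}

\begin{proof}
Consider the smooth tame map
$$
\Psi(Y,u)=\Phi_Y^*\alpha-e^u\alpha ,
$$
with values in the odd $1$-forms on $N$. A variation $\dot Y$ gives a variation of $\Phi=\Phi_Y$ of the form $Z\circ\Phi$. The correspondence between $\dot Y$ and $Z$ is smooth tame in both directions, and
$$
D\Psi(Y,u)(\dot Y,\dot u)=\Phi^*L_Z\alpha-\dot u\,e^u\alpha .
$$

Let $\chi$ be admissible and let $\eta$ be an odd $1$-form. We solve the equation $D\Psi(Y,u)(\dot Y,\chi\dot\psi)=\eta$. Write $\Phi_*=(\Phi^{-1})^*$. The even function $b=\big(\Phi_*(\chi e^u\alpha)\big)(X)$ is close to $\chi$ when $(Y,u)$ is small. By Lemma \ref{tame} we can put
$$
w=-A_{Y,b}^{-1}\,\Pi\big((\Phi_*\eta)(X)\big),\qquad\dot\psi=P(w\circ\Phi),\qquad\xi=\Phi_*(\eta+\chi\dot\psi\,e^u\alpha).
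$$
Then $\xi$ is odd and
$$\Pi(\xi(X))=\Pi\big((\Phi_*\eta)(X)\big)+A_{Y,b}w=0.$$
Taking $Z=Z_\xi$ from Lemma \ref{coh}, we get $\Phi^*L_Z\alpha-\chi\dot\psi e^u\alpha=\eta$. The solution $(\dot Y,\dot\psi)$ is linear in $\eta$ and smooth tame in $(Y,u,\eta)$. If all the data are $G$-invariant, so is the solution.

To prove (b), consider the map $(u_0,Y,\psi)\mapsto\big(u_0,\Psi(Y,u_0+\chi\psi)\big)$. Its derivative is triangular, and so has a smooth tame family of right inverses near $0$. By (H2), the image contains $(u_0,0)$ for all small $u_0$.

To prove (a), we take $\chi=1$ and work in the spaces of $G$-invariant objects. For $f\in E$, the pair $p_f=(Z_{f\alpha},f)$ lies in the kernel of $D\Psi(0)$. For a pair $q=(Y_1,u_1)$ put
$$\widetilde\Psi(t,f,q)=t^{-2}\Psi(tp_f+t^2q).$$
By Taylor's formula,
$$
\widetilde\Psi=D\Psi(0)q+\int_0^1(1-s)\,D^2\Psi\big(s(tp_f+t^2q)\big)\{p_f+tq,\,p_f+tq\}\,ds .
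$$
So $\widetilde\Psi$ is smooth tame near $(0,0,0)$ and vanishes at that point. Moreover $D_q\widetilde\Psi=D\Psi(tp_f+t^2q)$. Therefore (H2) applies to $(t,f,q)\mapsto(t,f,\widetilde\Psi)$. It yields a smooth map $q(t,f)$ with $\Psi(tp_f+t^2q(t,f))=0$.
\end{proof}

\subsection{The size of the space $\K(\Or)$}
For part (ii) we must show that $\K(\Or)$ is large.

\begin{lem}\label{conj}
Let $h$ be a distribution on $M$ which annihilates $\K$ and is smooth outside a finite set $B$. Suppose that, near a regular point $x$, it differs from a non-zero multiple of $\delta_x$ by a smooth function. Then $\pi\tau(v)\in B$ for every $v\in\pi^{-1}(x)$.
\end{lem}

\begin{proof}
By Corollary \ref{dec}, $h=Pw$ with $w$ even and invariant. Suppose that $\pi\tau(v)\notin B$. Choose $\chi\ge0$ vanishing near $B$ and positive at $\pi\tau(v)$. Then $A_{0,\chi}w=\Pi(\chi h)$ is smooth.

Let $\xi\ne0$ be a covector at $x$ with $\xi(v)=0$. Its lift $\pi^*\xi$ at $v$ annihilates $X$ and $V$. Apply Lemma \ref{loc} on a slice centred at $v$. Since $\chi(\tau v)>0$, the operator $T_a$ is elliptic at the restriction of $\pi^*\xi$. Hence $(v,\pi^*\xi)\notin WF(w)$. As $w$ is even, the same holds at $-v$.

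At every other $v'\in\pi^{-1}(x)$ we have $(\pi^*\xi)(X)=\xi(v')\ne0$. There $Xw=0$ implies $(v',\pi^*\xi)\notin WF(w)$. The rule for the wave front set of a fibre integral ([H\"o], \S8.2) now gives $(x,\xi)\notin WF(h)$. This is false for a Dirac mass.
\end{proof}

\begin{lem}\label{big}
Suppose that $\Or$ is not covered by $\R P^2$. Then $\K(\Or)$ has infinite dimension. So does $\{f-f\circ\kappa:f\in\K(\Or)\}$, for every isometry $\kappa\ne\id$ of $\Or$.
\end{lem}

\begin{proof}
We treat the two assertions together. Lift $\kappa$ to an isometry of $M$ commuting with $\iota$. Put $\Gamma=\{\id,\iota\}$ in the first case and $\Gamma=\{\id,\iota,\kappa,\kappa\iota\}$ in the second. Assume that the space in question is finite dimensional.

Let $x\in M$ be a regular point whose images under the distinct elements of $\Gamma$ are distinct. Such points are dense. Consider on $\K(\Or)$ the functional $f(x)$ in the first case, and $f(x)-f(\kappa x)$ in the second. Expanding in an orthonormal basis of the finite dimensional space, we see that it is given by integration against a smooth function. Subtracting this function and averaging over $\iota$, we obtain a distribution as in Lemma \ref{conj}, with $B=\Gamma x$. Hence the closed sets $\{v:\pi\tau(v)=\gamma\pi(v)\}$, $\gamma\in\Gamma$, cover $N$. The union of their interiors is dense.

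Suppose that $\pi\tau=\gamma\pi$ on an open set. By \eqref{frame},
$$
d\tau(X)=(1+Xt)X,\qquad d\tau(V)=J'(t)V+(Vt)X,\qquad\tau^*\alpha=\alpha+dt,
$$
where $t=t(v)$. Here $J'(t)<0$, and $1+Xt\ge0$ by Sturm's separation theorem. The first formula gives $(1+Xt)\tau(v)=d\gamma(v)$, so that $\tau=d\gamma$ on the open set. The second then shows that $\gamma$ reverses orientation, and the third that $dt=0$.

Thus the closed sets $\{\tau=d\gamma\}$, for the orientation reversing $\gamma\in\Gamma$, cover $N$. They are disjoint, because such an isometry is determined by the image of one unit vector. As $N$ is connected, there are an orientation reversing $\gamma\in\Gamma$ and a constant $t$ with
$$d\gamma=\tau=\varphi_t\quad\text{on }N.$$

Suppose first that $\gamma=\iota$. If $M$ is spherical, its universal cover is a sphere with constant first conjugate distance. By Green's theorem [Gr63] this sphere is round. Then the antipodal map is a lift of $\iota$, so $\Or$ is covered by $\R P^2$, contrary to the hypothesis. If $M=S^2(m,n)$ with $m>n$, then $\iota$ fixes the cone point of order $m$ and reverses the fibre over it. The manifold $N$ is the union of two solid tori, one of which has this fibre as its core. So the fibre generates $\pi_1(N)=\Z/(m+n)$. Since $d\iota=\varphi_t$ is homotopic to the identity, $m+n\le2$, which is impossible.

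It remains to consider $\gamma\in\{\kappa,\kappa\iota\}$. Then $\gamma$ maps every geodesic to itself, so $(1-\kappa^*)f\in\K(\Or)$ for all $f\in C^\infty(\Or)$. By our assumption, $(1-\kappa^*)^2$ has finite rank on $C^\infty(\Or)$. But take a non-empty open set $U$ with $\kappa U\cap U=\emptyset$. For $f$ supported in $U$ we have $(1-\kappa^*)^2f=-2f\circ\kappa$ on $\kappa^{-1}U$. So the rank is infinite, a contradiction.
\end{proof}

\subsection{Proof of part (ii)}
We use a standard slice argument. Let $\mathcal C$ be the group of conformal automorphisms of $\Or$. The Riemann surface underlying $M$ is the sphere, so the lifts of these automorphisms form a closed group of M\"obius and anti-M\"obius transformations. The formula
$$\gamma^*(\varrho^2g)=(\varrho\cdot\gamma)^2g,\qquad \varrho\cdot\gamma:=(\varrho\circ\gamma)\,|\mathrm{Jac}\,\gamma|^{1/2},$$
defines a unitary action of $\mathcal C$ on $L^2(\Or)$. The stabilizer of a smooth $\varrho>0$ is the isometry group of $\varrho^2g$.

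When $\gamma$ leaves all compact sets, the area of $\gamma^*g$ concentrates near a point, so $1\cdot\gamma\to0$ weakly. The orbit $\Sigma$ of the constant $1$ is therefore a closed, embedded, finite dimensional submanifold. The nearest point projection onto $\Sigma$ is smooth and equivariant on an invariant neighborhood of $\Sigma$.

For $\varrho$ near $1$, write its projection as $1\cdot\gamma(\varrho)$, with $\gamma(\varrho)$ smooth and $\gamma(1)=\id$. Put
$$\nu(\varrho)=\varrho\cdot\gamma(\varrho)^{-1}-1.$$
By equivariance, the isometry group of $\varrho^2g$ is conjugate to the group of those isometries of $g$ which fix $\nu(\varrho)$.

Let $E\subset\K(\Or)$ be finite dimensional and orthogonal to $T_1\Sigma$. Let $u(t,f)$ be given by Theorem \ref{gen}(a). Then $\gamma(e^{u(t,f)})=\id+O(t^2)$, so that
\begin{equation}\label{nu}
\nu(e^{u(t,f)})=tf+t^2\nu_1(t,f),
\end{equation}
where $\nu_1$ is smooth with values in $L^2$.

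Suppose that $g$ has an isometry $\kappa\ne\id$. By Lemma \ref{big}, there is $f\in\K(\Or)$ orthogonal to $T_1\Sigma$ with $f\circ\kappa\ne f$. For small $t\neq0$, the function \eqref{nu} is not fixed by $\kappa$. We obtain Besse metrics arbitrarily close to $g$ whose isometry groups are isomorphic to proper closed subgroups of that of $g$.

All our results hold at every Besse metric, so this step can be repeated. At each step the pair (dimension, number of components) of the isometry group decreases in the lexicographic order. After finitely many steps the group is trivial. The steps can be chosen with arbitrarily small sum, which proves the first assertion of (ii).

Now let $g$ have trivial isometry group. Then so do the nearby metrics $\varrho^2g$, and two of them are isometric only if they have the same $\nu(\varrho)$. By Lemma \ref{big}, we may take $E$ of any dimension. For a fixed small $t\ne0$, the map \eqref{nu} is an embedding in $f$ near $0$. To make the family pass through $g$ itself, note that $p_0=0$ and $\widetilde\Psi(t,0,0)=0$ in the proof of Theorem \ref{gen}. We may therefore argue as follows.

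Let $P_E$ be the orthogonal projection onto $E$, and consider the map
$$(Y,u)\longmapsto\big(\Psi(Y,u),\,P_E\,\nu(e^u)\big)$$
on $\iota$-invariant pairs. Let $W(Y,u)$ be the right inverse of $D\Psi$ constructed above. The vectors $p_f-W D\Psi\,p_f$, $f\in E$, lie in the kernel of $D\Psi$. At the origin the derivative of the second component sends them to $f$, so near the origin it maps them isomorphically onto $E$. This gives a smooth tame family of right inverses for the whole map. The local right inverse in (H2), constructed at the origin, sends $0$ to $0$. It provides a smooth family of Besse metrics $e^{2u(f)}g$, for $f$ near $0$ in $E$, with $u(0)=0$ and $P_E\,\nu(e^{u(f)})=f$. These metrics are pairwise non-isometric. The main theorem is proved. \qed

\subsection{Proof of Corollary \ref{fin}}
Write $\ell=p/q$ in lowest terms, and put $m=q$, $n=2p-q$. We use Theorem A of [LM22]. It associates a Finsler metric on $S^2$ to each Weyl connection on $S^2(m,n)$ whose geodesics are closed and whose symmetrized Ricci tensor is positive definite. This Finsler metric has constant curvature $1$ and only closed geodesics, the shortest of length $2\pi\ell$. The orbifold with its Weyl structure is recovered canonically as the space of oriented Finsler geodesics.

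For $h(x)=(m-n)x/2$, the metric \eqref{rev} has curvature $c/(c+h)^3>0$, where $c=(m+n)/2$. By the main theorem there is a nearby Besse metric with positive curvature and trivial isometry group. Apply the above correspondence to its Levi-Civita connection.

The flow of a Killing field of the Finsler metric acts on $S^2(m,n)$ by conformal maps preserving the connection. Such maps are homotheties, hence isometries by compactness, hence trivial. So the Killing field is tangent to every geodesic, and it vanishes. \qed

\subsection{Proof of Corollary \ref{germ}}
In \eqref{rev} take $m=n=1$, with $h(x)=2x-1$ near $x=1/2$. We get a Zoll metric $g$ which equals $4\,d(\sin r)^2+\sin^2r\,d\vartheta^2$ on a band. It is flat there. Let $z$ be a Euclidean coordinate centred at a point of the band. For large $j$, let $\chi_j\ge0$ be smooth and vanish exactly on $B_j=\{|z|\le1/j\}$.

Let $T$ be the common length of the geodesics. Since $J'(T)=1$ and $J'(t(v))<0$, we have $t(v)<T$. The geodesics are simple, so $\pi\tau(v)\ne\pi(v)$ for all $v$. By compactness, $\chi_j$ is an elliptic weight for large $j$.

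By Lemma \ref{fred}, the spaces $\{w\in\E:\chi_jPw=0\}$ are finite dimensional. They decrease with $j$, and their intersection is zero by Lemma \ref{inj}. So some $\chi_j$ is admissible, and we fix it.

Write the given metric near the given point as $e^{2\lambda(z)}|dz|^2$, with $\lambda(0)=0$. Let $\beta$ be a cut-off function supported in the Euclidean chart and equal to $1$ on $B_j$. The functions $u_0=\beta(z)\lambda(\varepsilon z)$ tend to $0$ in $C^\infty$ as $\varepsilon\to0$. For small $\varepsilon$, Theorem \ref{gen}(b) gives a Zoll metric $g'$ equal to $e^{2\lambda(\varepsilon z)}|dz|^2$ on $B_j$. The map $z\mapsto\varepsilon z$ is an isometry from $(B_j,\varepsilon^2g')$ onto a neighborhood of the given point. \qed

\section{Open problems}

Our results are local in the space of metrics. They do not decide whether the Besse metrics on a given orbifold form a connected space. For the sphere this question is raised in [LeM02].

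We do not know whether every elliptic weight is admissible. This is true on the round sphere, where $Pw$ is invariant under the antipodal map. In general it amounts to a unique continuation property for the functions $Pw$, $w\in\E$.

Corollary \ref{germ} suggests a global question. Recall that a Riemannian disc is {\it simple} if its boundary is strictly convex and it has no trapped geodesics and no conjugate points.

\vskip 0.2cm
\noindent{\bf Question:} Does every simple disc embed isometrically in a Zoll sphere?

\vskip 0.4cm
\begin{center}\textbf{References}\end{center}
\vskip 0.2cm

\noindent[ABB24] L. Asselle, G. Benedetti, M. Berti: {\it Zoll magnetic systems on the two-torus: a Nash--Moser construction}. Adv. Math., V.452 (2024).

\noindent[AG] L. Ambrozio, D. Guajardo: {\it Equivariant constructions of spheres with Zoll families of minimal spheres}. Adv. Math.

\noindent[AMN25] L. Ambrozio, F. C. Marques, A. Neves: {\it Riemannian metrics on the sphere with Zoll families of minimal hypersurfaces}. J. Differential Geom. (2025).

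\noindent[Be78] A. L. Besse: {\it Manifolds all of whose geodesics are closed}. Springer, Berlin, 1978.

\noindent[BFIMZ21] R. L. Bryant, P. Foulon, S. Ivanov, V. S. Matveev, W. Ziller: {\it Geodesic behavior for Finsler metrics of constant positive flag curvature on $S^2$}. J. Differential Geom., V.117 (2021), 1--22.

\noindent[BLP24] J. Bohr, T. Lefeuvre, G. P. Paternain: {\it Invariant distributions and the transport twistor space of closed surfaces}. J. London Math. Soc., V.109 (2024).

\noindent[BP26] J. Bohr, G. P. Paternain: {\it Zoll magnetic structures and ruled surfaces}. arXiv:2606.25173.

\noindent[Co00] J. Corvino: {\it Scalar curvature deformation and a gluing construction for the Einstein constraint equations}. Comm. Math. Phys., V.214 (2000), 137--189.

\noindent[GG81] D. Gromoll, K. Grove: {\it On metrics on $S^2$ all of whose geodesics are closed}. Invent. Math., V.65 (1981), 175--177.

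\noindent[GK80] V. Guillemin, D. Kazhdan: {\it Some inverse spectral results for negatively curved $2$-manifolds}. Topology, V.19 (1980), 301--312.

\noindent[Gr63] L. W. Green: {\it Auf Wiedersehensfl\"achen}. Ann. of Math., V.78 (1963), 289--299.

\noindent[Gu76] V. Guillemin: {\it The Radon transform on Zoll surfaces}. Adv. Math., V.22 (1976), 85--119.

\noindent[GUW09] V. Guillemin, A. Uribe, Z. Wang: {\it Geodesics on weighted projective spaces}. Ann. Global Anal. Geom., V.36 (2009), 205--220.

\noindent[Ha82] R. S. Hamilton: {\it The inverse function theorem of Nash and Moser}. Bull. Amer. Math. Soc., V.7 (1982), 65--222.

\noindent[H\"o] L. H\"ormander: {\it The analysis of linear partial differential operators}, I and III. Springer, Berlin, 1983 and 1985.

\noindent[La20] C. Lange: {\it On metrics on $2$-orbifolds all of whose geodesics are closed}. J. Reine Angew. Math., V.758 (2020), 67--94; arXiv:1603.08455.

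\noindent[La26] C. Lange: {\it Rigidity and deformations of Besse families of minimal hypersurfaces}. arXiv:2610.33261.

\noindent[LeM02] C. LeBrun, L. J. Mason: {\it Zoll manifolds and complex surfaces}. J. Differential Geom., V.61 (2002), 453--535.

\noindent[LeM10] C. LeBrun, L. J. Mason: {\it Zoll metrics, branched covers, and holomorphic disks}. Comm. Anal. Geom., V.18 (2010), 475--502.

\noindent[LM22] C. Lange, T. Mettler: {\it Deformations of the Veronese embedding and Finsler $2$-spheres of constant curvature}. J. Inst. Math. Jussieu, V.21 (2022); arXiv:1812.00827.

\noindent[Pr09] C. Pries: {\it Geodesics closed on the projective plane}. Geom. Funct. Anal., V.18 (2009), 1774--1785.

\end{document}
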